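\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}[1]{\,(\mathrm{mod}\ #1)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\rad}{rad}

\begin{document}
\title[Beyond the square-root barrier for $\GL_2$ and $\GL_3$]{A Bombieri--Vinogradov theorem beyond the square-root barrier for $\GL_2$ and $\GL_3$}
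\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_2$ or $\GL_3$ over $\Q$. We prove that its Hecke eigenvalues cancel over the primes $p\le x$ in a fixed residue class, on average over moduli that exceed $x^{1/2}$ by a power of $x$. With triply well-factorable weights, the level of distribution is $3/5$ for $\GL_2$ and $4/7$ for $\GL_3$. With absolute values and smooth squarefree moduli, it is $1/2+1/180$. The best previous level was $1/2$, which is also what the generalized Riemann hypothesis gives. We assume neither self-duality nor the Ramanujan conjecture. The main ingredient is a bilinear estimate that covers both very unbalanced and balanced convolutions. As applications, we pass the square-root barrier for primes with prescribed splitting in any cubic or quartic field, and for sign changes of Hecke eigenvalues.
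\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Bombieri--Vinogradov theorem says that the primes up to $x$ are equidistributed in the reduced residue classes to almost all moduli $d\le x^{1/2-\eps}$. The exponent $1/2$ is a natural barrier, because the generalized Riemann hypothesis (GRH) yields the same range. To pass it, one fixes the residue class and uses factorizations of the moduli. Following work of Fouvry and Iwaniec \cite{FoI}, Bombieri, Friedlander and Iwaniec \cite{BFI} obtained the level of distribution $4/7$ with well-factorable weights. With triply well-factorable weights, Maynard \cite{May} reached $3/5$, Lichtman \cite{Lic} reached $66/107$, and Pascadi \cite{Pas} reached $5/8$. Zhang \cite{Zh} passed the barrier with absolute values for smooth moduli, and Polymath \cite{Pol} raised his level to $1/2+7/300$.

Less is known when the primes are weighted by the coefficients $\lambda_\pi(p)$ of a cuspidal automorphic representation $\pi$ of $\GL_n$. For $n=2$, early results of Grupp and Perelli were improved to level $1/2$ by Acharya \cite{Ach} and by Jiang and L\"u \cite{JiL}. Jiang, L\"u, Thorner and Wang \cite{JLTW} then removed all unproven hypotheses in every rank. Over $\Q$, their theorem gives
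\begin{equation}\label{JLTW}
\sum_{d\le x^{\min\{1/2,\,2/n\}-\eps}}\ \max_{(a,d)=1}\Big|\sum_{\substack{p\le x\\ p\equiv a\md d}}\lambda_\pi(p)\Big|\ll\frac{x}{(\log x)^A}
\end{equation}
if $\pi$ is self-dual and has no quadratic self-twist. These two conditions enter through a Siegel--Walfisz estimate, which Harcos and Thorner \cite{HT} have since proved for all $\pi$. It is noted in \cite{JLTW} that the level should be $1$. As far as we know, no level above $1/2$ has been proved for a general cusp form, even on $\GL_2$.

In this paper we pass the barrier for all cusp forms on $\GL_2$ and $\GL_3$. Let $\mathfrak F_n$ be the set of cuspidal automorphic representations of $\GL_n(\mathbb A_\Q)$ whose central character has finite order, and let $q_\pi$ be the conductor of $\pi\in\mathfrak F_n$. For the applications it is convenient to allow $n=1$, in which case we always exclude the trivial character. Following \cite{May}, a sequence is \emph{triply well-factorable of level $D$} if, whenever $D=D_1D_2D_3$ with $D_i\ge1$, it is the Dirichlet convolution of three sequences bounded by $1$ and supported on $[1,D_1]$, $[1,D_2]$ and $[1,D_3]$. An integer is \emph{$y$-smooth} if it has no prime factor larger than $y$.

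\begin{theorem}\label{thm1}
Let $n\le3$, and fix $\pi\in\mathfrak F_n$, an integer $a\ne0$, and $A,\eps>0$. Put $\vartheta_1=\vartheta_2=3/5$ and $\vartheta_3=4/7$. If $(\xi_d)$ is triply well-factorable of level $x^{\vartheta_n-\eps}$, then
\[
\sum_{(d,aq_\pi)=1}\xi_d\sum_{\substack{p\le x\\ p\equiv a\md d}}\lambda_\pi(p)\ll_{\pi,a,A,\eps}\frac{x}{(\log x)^A}.
\]
\end{theorem}

\begin{theorem}\label{thm2}
For every $\eps>0$ there exists $\eta>0$ with the following property. If $n\le3$, $\pi\in\mathfrak F_n$, $a\neq0$ and $A>0$, then
\[
\sum_{\substack{d\le x^{1/2+1/180-\eps},\ (d,aq_\pi)=1\\ d\text{ squarefree and $x^\eta$-smooth}}}\Big|\sum_{\substack{p\le x\\ p\equiv a\md d}}\lambda_\pi(p)\Big|\ll_{\pi,a,A,\eps}\frac{x}{(\log x)^A}.
\]
\end{theorem}

\begin{remark}~
\begin{enumerate}
\item GRH bounds each inner sum by $x^{1/2+o(1)}$, which does not suffice for either theorem. Our implied constants are ineffective.
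\item The factorable weights of the $\beta$-sieve with $\beta\ge2$ are linear combinations of triply well-factorable sequences; see \cite{May}. The moduli in Theorem \ref{thm2} form a positive proportion of all moduli.
\item Unlike \eqref{JLTW}, our results concern a fixed residue class, and we work only over $\Q$. We do not improve \eqref{JLTW} for $n\ge4$, where no Type I estimate beyond level $2/n$ is available to us.
\end{enumerate}
\end{remark}

The proofs for the primes do not transfer directly. They combine a bilinear (Type II) estimate in a limited range with Poisson summation in the long unweighted variables that remain. For example, the Type II estimate in \cite{May} needs a factor of size between $x^\eps$ and $x^{2/5}$, and the remaining terms reduce to the divisor function. For $\pi$, that function is replaced by $\lambda_\pi*\lambda_\pi$. Its $L$-function has degree $2n\ge4$, so its functional equation gives nothing beyond $x^{1/2}$. The Type II estimates of \cite{Zh,Pol} leave out short factors instead, and these are a serious obstacle when $n=3$. Moreover, those estimates are stated for divisor-bounded coefficients, which here would mean the Ramanujan conjecture.

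We therefore prove a Type II estimate that has no gap in its range and involves only $\ell^2$-norms, denoted by $\|\cdot\|$. It applies to weights of either of the following kinds:
\begin{enumerate}
\item[(W1)] $(\xi_d)$ is triply well-factorable of level $x^{3/5-\eps}$;
\item[(W2)] $|\xi_d|\le1$, and $(\xi_d)$ is supported on squarefree $x^\eta$-smooth $d\le x^{1/2+1/180-\eps}$.
\end{enumerate}

\begin{theorem}\label{thm3}
Fix nonzero integers $a\mid P$ and $0<\eps<10^{-3}$, and let $\eta>0$ be sufficiently small in terms of $\eps$. Let $(\xi_d)$ be supported on integers coprime to $P$ and satisfy \textup{(W1)} or \textup{(W2)}. Let $(\alpha_m)$ be supported on $(M,2M]$, and let $(\beta_l)$ be supported on an interval $I\subseteq(L,2L]$ of length $N$, where
\begin{equation}\label{sizes}
x^{1-\eta}\le LM\le x,\qquad x^\eta\le N\le x^{-\eta}M,\qquad N=L\ \text{ or }\ N\ge x^{1/2-3\eta}.
\end{equation}
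Let $Z$ be a fixed positive power of $\log x$. Let $\Delta$ be the maximum of $|\sum_{(l,q)=1}\beta_l\chi(l)|$ over $q\le x^2$ and over primitive $\chi$ whose conductor is at most $Z$ and coprime to $P$. Then
\[
\sum_d\xi_d\sum_{ml\equiv a\md d}\alpha_m\beta_l\ll(\log x)^{C}M^{1/2}\|\alpha\|\big(Z^{1/2}\Delta+Z^{-1/2}N^{1/2}\|\beta\|\big),
\]
where $C$ is an absolute constant.
\end{theorem}

The proof uses Linnik's dispersion method as developed in \cite{Fou,BFI}. For (W1) we follow Maynard \cite{May} and apply the bounds of Deshouillers and Iwaniec \cite{DI}. We factor both copies of the modulus, where Maynard factors one, and this brings us arbitrarily close to $L=M$. At $L=M$ a diagonal term is just too large, and we reduce it by cutting $\beta$ into short intervals. Nearly balanced convolutions were treated earlier, in other ranges, by Fouvry \cite{Fou} and Zhang \cite{Zh}. For (W2) we use the $q$-analogue of van der Corput's method. When $L$ is large we apply it to the variable $l$, as in \cite{Pol}. When $L$ is small we apply it, after reciprocity, to one copy of the modulus.

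Theorem \ref{thm3} lets us use Vaughan's identity with a very short truncation. This has two benefits. One factor of the Type II sum then cancels in short intervals, as the balanced case requires. Also, the Type I sums are essentially sums of $\lambda_\pi(m)$ alone. For $n=3$ we bound these by adapting the treatment of the ternary divisor function in \cite{FKM} and \cite[Section 7]{Pol}.

Our first application is to the Chebotarev density theorem, for which Murty and Murty \cite{MM} proved a mean value theorem with level at most $1/2$.

\begin{corollary}\label{cor1}
Let $K/\Q$ be a Galois extension with discriminant $D_K$, whose group $G$ is dihedral or a subgroup of $S_4$. Fix a conjugacy class $\mathcal C\subseteq G$, an integer $a\ne0$, and $A,\eps>0$. For $(d,aD_K)=1$ put
\[
E(x;d)=\#\{p\le x:\ \mathrm{Frob}_p=\mathcal C,\ p\equiv a\md d\}-\frac{|\mathcal C|}{|G|}\frac{\li(x)}{\varphi(d)}.
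\]
Then $\sum_{(d,aD_K)=1}\xi_dE(x;d)\ll x(\log x)^{-A}$ if $(\xi_d)$ is triply well-factorable of level $x^{4/7-\eps}$, or of level $x^{3/5-\eps}$ when $G$ is dihedral. For some $\eta=\eta(\eps)>0$, the same bound holds for the sum of $|E(x;d)|$ over the squarefree $x^\eta$-smooth $d\le x^{1/2+1/180-\eps}$ coprime to $aD_K$.
\end{corollary}

The second application uses the cases $n=2$ and $n=3$ together. Under GRH, the Hecke eigenvalues of a non-CM newform change sign among the primes $p\equiv a\md d$ below $d^{2+\eps}$. For almost all smooth moduli we lower the exponent below $2$.

\begin{corollary}\label{cor2}
Let $\pi\in\mathfrak F_2$ correspond to a non-CM holomorphic newform with trivial character, and fix $a\ne0$ and $A>0$. There is an absolute $\eta>0$ such that the following holds for all but $O(D(\log D)^{-A})$ of the squarefree $D^\eta$-smooth $d\in(D,2D]$ coprime to $aq_\pi$. With $x=D^{1.98}$, each of the inequalities $\lambda_\pi(p)>0$ and $\lambda_\pi(p)<0$ is satisfied by at least $\li(x)/(9\varphi(d))$ primes $p\le x$ with $p\equiv a\md d$.
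\end{corollary}

\section{Properties of $L$-functions}

\subsection{Conventions}
Throughout, $x$ is large and $\cL=\log x$. We may assume that $\eps<10^{-3}$, since a triply well-factorable sequence of level $D$ is also one of any larger level. We take $\eta$ sufficiently small in terms of $\eps$, and $\delta>0$ sufficiently small in terms of $\eta$. The constants in exponents $O(\eta)$ and $O(\delta)$ are absolute. Other implied constants may depend on all fixed parameters. We write $m\sim M$ for $M<m\le2M$, $e(t)=e^{2\pi it}$, and $\tau$ for the divisor function. The squarefull part of $m$ is the product of the $p^j\,\|\,m$ with $j\ge2$. We often use the divisor bound, and the fact that the reciprocals of the squarefull numbers above $Y$ have sum $O(Y^{-1/2})$.

\subsection{Automorphic $L$-functions}
Let $\pi\in\mathfrak F_n$ with $n\le 3$. Define $\lambda_\pi$, $\mu_\pi$ and $\Lambda_\pi$ as the Dirichlet coefficients of $L(s,\pi)$, $1/L(s,\pi)$ and $-L'(s,\pi)/L(s,\pi)$. Thus $\Lambda_\pi(p)=\lambda_\pi(p)\log p$. By \cite{LRS,MS}, the Satake parameters at $p$ have modulus at most $p^{2/5}$. If $p\nmid q_\pi$, the same holds for their inverses, and their product has modulus $1$. Hence
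\begin{equation}\label{local}
|\mu_\pi(p^j)|\le3p^{2/5}\quad(p\nmid q_\pi),\qquad \mu_\pi(p^j)=0\quad(j>n).
\end{equation}
By Rankin--Selberg theory and the inequalities of \cite[Section 5]{JLTW}, which do not use self-duality, we have for $y\ge1$
\begin{equation}\label{l2}
\begin{gathered}
\sum_{m\le y}\big(|\lambda_\pi(m)|^2+|\mu_\pi(m)|^2\big)\ll y,\\
\sum_{m\le y}\big(|\Lambda_\pi(m)|^2+(|\lambda_\pi|*|\mu_\pi|)(m)^2\big)\ll y(\log2y)^{15}.
\end{gathered}
\end{equation}

\subsection{$\GL_1$-twists}
Let $\chi$ be a primitive character modulo $f$, with $(f,q_\pi)=1$ and $\chi(-1)=\pm1$. Let $\fg(\chi)$ be its Gauss sum divided by $\sqrt f$. Then $L(s,\pi\otimes\chi)=\sum_m\lambda_\pi(m)\chi(m)m^{-s}$ is entire, and
\begin{equation}\label{FE}
L(s,\pi\otimes\chi)=\omega_f\,\chi(q_\pi)\,\fg(\chi)^nf^{n(1/2-s)}G_\pm(s)L(1-s,\widetilde\pi\otimes\overline\chi);
\end{equation}
see \cite{BR}. Here $|\omega_f|=1$, and $\omega_f$ depends only on $\pi$ and $f$. The functions $G_\pm$ depend only on $\pi$, and are holomorphic and of polynomial growth for $-1\le\re s\le1/2$.

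Harcos and Thorner \cite[Theorem 1.1]{HT} proved that for every $\eps_0>0$ there is $c=c(\pi,\eps_0)>0$ such that
\begin{equation}\label{ZFR}
|L(\sigma+it,\pi\otimes\chi)|\ge c\,(f(|t|+3))^{-\eps_0}\qquad\text{for}\quad\sigma\ge1-c\,(f(|t|+3))^{-\eps_0}.
\end{equation}

\section{Preliminary reductions and Vaughan's identity}\label{sec:red}

Put $P=aq_\pi$. Restricting a triply well-factorable sequence to the integers coprime to $P$ preserves that property. The absolute values in Theorem \ref{thm2} can be replaced by weights satisfying (W2). So in both theorems we may suppose that $\xi$ is supported on integers coprime to $P$ and satisfies (W1) or (W2). We must bound
\[
\sum_{p\le x}\lambda_\pi(p)\Xi(p),\qquad\text{where}\quad \Xi(m)=\sum_{d\mid m-a}\xi_d.
\]
We have $|\Xi(m)|\le\tau(|m-a|)^3$ for $m\ne a$, and $\Xi(a)\ll x^{2/3}$.

Let $B$ be large in terms of $A$. Choose a smooth $w$, supported on $[\cL^{-B},1]$, with $w^{(j)}\ll_j\cL^{Bj}$ and with $w(t)=1/\log(xt)$ on $[2\cL^{-B},1-\cL^{-B}]$. Then
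\begin{equation}\label{smooth}
\sum_{p\le x}\lambda_\pi(p)\Xi(p)=\sum_m\Lambda_\pi(m)\Xi(m)w(m/x)+O(x\cL^{-A}).
\end{equation}
Indeed, the summands differ at only $O(x\cL^{-B})$ integers. The error is then bounded by H\"older's inequality, \eqref{l2} and $\sum_{m\le 2x}\tau(m)^{12}\ll x\cL^{O(1)}$.

Let $X=x^\eta$. For an arithmetic function $F$, let $F^{\le}$ and $F^{>}$ be its restrictions to $m\le X$ and $m>X$. Put $b_\pi=\mu_\pi^{>}*\lambda_\pi$. This function vanishes on $[1,X]$, and
\begin{equation}\label{bpi}
b_\pi(l)=-(\mu_\pi^{\le}*\lambda_\pi)(l)\qquad(l>1).
\end{equation}
From $\Lambda_\pi^>=\Lambda_\pi^>*\mu_\pi*\lambda_\pi$ and $\Lambda_\pi*\lambda_\pi=\lambda_\pi\log$ we obtain Vaughan's identity in the form used in \cite{JLTW}:
\[
\Lambda_\pi^{>}=\mu_\pi^{\le}*(\lambda_\pi\log)-\mu_\pi^{\le}*\Lambda_\pi^{\le}*\lambda_\pi+b_\pi*\Lambda_\pi^{>}.
\]
Accordingly, the sum on the right of \eqref{smooth} is $S_1-S_2+S_3$. We call $S_1$ and $S_2$ the Type I sums, and $S_3$ the Type II sum.

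\section{Estimates of Siegel--Walfisz type}

\begin{lemma}\label{SW}
Fix $B_0>0$. Let $q\le x^2$, and let $\chi$ be primitive with conductor at most $\cL^{B_0}$ and coprime to $q_\pi$. Write $\Sigma_F(y)=\sum_{m\le y,\,(m,q)=1}F(m)\chi(m)$. For $X\le y\le2x$ we have
\[
\Sigma_{\Lambda_\pi}(y)\ll y\cL^{-B_0},\qquad \Sigma_{b_\pi}(y)\ll \min\{y\cL^{-B_0},\,Xy^{4/5}\}.
\]
\end{lemma}

\begin{proof}
The first bound without the condition $(m,q)=1$ is the Siegel--Walfisz theorem of \cite[Theorem 2.1]{HT}. That condition changes the sum by $O(y^{2/5}\cL^2)$.

Now let $F\in\{\lambda_\pi,\mu_\pi\}$ and $1\le T\le y\le 2x$. Replace the cutoff $m\le y$ by a smooth one that falls from $1$ to $0$ on $[y,y+y/T]$. By \eqref{l2}, this costs $O(yT^{-1/2})$. The smoothed sum is
\[
\frac1{2\pi i}\int_{(1+1/\cL)}L^{(q)}(s,\pi\otimes\chi)^{\pm1}\,y^s\,\Omega(s)\,ds,\qquad \Omega(s)\ll_j\frac{1}{|s|}\Big(1+\frac{|s|}T\Big)^{-j},
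\]
where the superscript $(q)$ removes the Euler factors at $p\mid q$.

For $F=\lambda_\pi$, move the contour to $\re s=1/2$. There the removed factors are $x^{o(1)}$. The convexity bound and the choice $T=y^{2/5}$ give $\Sigma_{\lambda_\pi}(y)\ll x^{o(1)}y^{4/5}$. By \eqref{bpi} and \eqref{l2}, this yields $\Sigma_{b_\pi}(y)\ll Xy^{4/5}$.

Next let $y\ge X^{1/2}$, and take $T$ to be a large power of $\cL$. Truncate the integral at height $T^2$ and move it to $\re s=1-\cL^{-1/2}$. In the region crossed, $L(s,\pi\otimes\chi)^{\pm1}\ll\cL$ by convexity and \eqref{ZFR}. The product of the removed factors, and its inverse, are
\[
\ll\exp\Big(\sum_{p\mid q}|\lambda_\pi(p)|p^{-\re s}\Big)\ll\cL^{O(1)}.
\]
Here the primes $p\le\cL^2$ contribute $O(\log\cL)$ to the sum by \eqref{l2}, and the $O(\cL)$ others contribute $O(1/\cL)$ each. Hence $\Sigma_F(y)\ll y\cL^{-B_1}$ for every fixed $B_1$.

Finally, by \eqref{bpi}, $1-\Sigma_{b_\pi}(y)$ is the sum of $\mu_\pi(k)\lambda_\pi(j)\chi(jk)$ over $jk\le y$ with $k\le X$ and $(jk,q)=1$. Apply the last bound to the sum over $j$ when $k\le\sqrt y$, and to the sum over $k$ otherwise. This gives $\Sigma_{b_\pi}(y)\ll y\cL^{1-B_1}$.
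\end{proof}

\section{Auxiliary estimates}

All moduli in this section are at most $x^{O(1)}$. If $\Phi$ has period $\rho$, put $\widehat\Phi(h)=\sum_{t\md\rho}\Phi(t)e(ht/\rho)$. For an interval $J$ of length at most $T$, where $T\ge1$, completion gives
\begin{equation}\label{complete}
\sum_{t\in J}\Phi(t)\ll\frac T\rho|\widehat\Phi(0)|+\sum_{0<|h|\le\rho/2}\frac{|\widehat\Phi(h)|}{|h|}.
\end{equation}
The first lemma is a form of Heath-Brown's $q$-analogue of van der Corput's method; compare \cite[Section 4]{Pol}.

\begin{lemma}\label{vdC}
Let $\rho_2$ be squarefree and coprime to $\rho_1$. Let $\Phi_1$ have period $\rho_1$ and satisfy $|\Phi_1|\le1$. Let $\Phi_2(t)=\prod_{p\mid\rho_2}e\big(c_p\overline{(t+b_p)}/p\big)$, where $p\nmid c_p$ and a factor is read as $0$ when $p\mid t+b_p$. Then
\[
\sum_{t\in J}\Phi_1(t)\Phi_2(t)\ll x^{o(1)}\big(T^{1/2}\rho_1^{1/2}+T^{1/2}\rho_2^{1/4}+T\rho_2^{-1/4}\big).
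\]
\end{lemma}

\begin{proof}
We may assume that $T\ge\rho_1$. Average over the shifts $t\mapsto t+j\rho_1$ with $1\le j\le T/\rho_1$, and remove $\Phi_1$ by the Cauchy--Schwarz inequality. The square of the sum is then
\[
\ll T\rho_1+\rho_1\sum_{1\le j\le T/\rho_1}\Big|\sum_{t\in J_j}\Phi_2(t+j\rho_1)\overline{\Phi_2(t)}\Big|
\]
for certain intervals $J_j\subseteq J$. By Weil's bound for $p\nmid j$ and direct evaluation for $p\mid j$, the complete sum with frequency $h$ is $\ll x^{o(1)}\rho_2^{1/2}(h,j,\rho_2)^{1/2}$. By \eqref{complete}, the inner sum is $\ll x^{o(1)}(\rho_2^{1/2}+T(j,\rho_2)^{1/2}\rho_2^{-1/2})$. Summing over $j$ gives the lemma.
\end{proof}

For squarefree $f$, define
\[
K_f(t)=\frac{\sqrt f}{\varphi(f)}\sum_{\substack{\chi\md f\\ \chi\text{ primitive}}}\overline\chi(t)\fg(\chi)^n.
\]

\begin{lemma}\label{Kf}
We have $K_f(t)\ll x^{o(1)}$. If $n=3$, $f\ne f'$ and $(c,f)=(c',f')=1$, then for every interval $J$,
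\[
\sum_{t\in J}K_f(ct)\overline{K_{f'}(c't)}\ll x^{o(1)}[f,f']^{1/2}.
\]
\end{lemma}

\begin{proof}
Twisted multiplicativity of Gauss sums gives $K_f(t)=\prod_{p\mid f}K_p(t\,\overline{(f/p)}^{\,n})$. Each $K_p$ has mean zero and vanishes at $0$. For $p\nmid t$ we have $K_p(t)=\Kl_n(t;p)+O(1/p)$, where $\Kl_n$ is the normalized hyper-Kloosterman sum. Deligne's bound $|\Kl_n|\le n$ gives the first claim.

For $p\nmid cc'h$, the complete sums of $\Kl_3(ct;p)e(ht/p)$ and of $\Kl_3(ct;p)\overline{\Kl_3(c't;p)}e(ht/p)$ are $O(\sqrt p)$; see \cite[Proposition 6.11]{Pol}. So the summand $\Phi$, which has period $\rho=[f,f']$, satisfies $\widehat\Phi(h)\ll x^{o(1)}\rho^{1/2}(h,\rho)^{1/2}$. Also $\widehat\Phi(0)=0$, since some prime divides exactly one of $f$ and $f'$. Now apply \eqref{complete}.
\end{proof}

\begin{lemma}\label{DI}
Let $1\le Y_1,Y_2\le Y\le x$ and $1\le S\le x$. Let $G$ be smooth and supported where $y_1\asymp Y_1$ and $y_2\asymp Y_2$. Suppose that $\partial_{y_1}^i\partial_{y_2}^jG\ll_{i,j}(Y_1^{-i}Y_2^{-j})^{1-\eta_0}$ for a small fixed $\eta_0>0$. If $b(j,s_1,s_2)$ is supported on $0<|j|\le S^2$ and $1\le s_1,s_2\le S$, then
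\[
\sum_{j,s_1,s_2}b(j,s_1,s_2)\sum_{\substack{y_1,y_2\\(s_1y_1,s_2y_2)=1}}G(y_1,y_2)\,e\Big(\frac{j\,\overline{s_1y_1}}{s_2y_2}\Big)\ll x^{O(\eta_0)}\|b\|\big(Y^2S^4+Y^3S^{5/2}\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
This follows from \cite[Theorem 12]{DI}, in the form \cite[Theorem 2.1]{Dr} that allows our condition on the derivatives. For $|j|\sim J_0$ and $s_i\sim S_i$, that theorem gives the bound $x^{O(\eta_0)}\|b\|\mathcal K$, where
\[
\mathcal K^2=Y_2S_2(S_1S_2+J_0)(Y_2+S_1Y_1)+Y_2^2Y_1S_2\sqrt{(S_1S_2+J_0)S_1}+Y_1^2J_0S_1.
\]
We have used the corrected last term, as in \cite{May}.
\end{proof}

\section{Type I sums}

\begin{proposition}\label{typeI}
Let $w_1$ be smooth and supported on $[\cL^{-B},1]$, with $w_1^{(j)}\ll_j\cL^{Bj+1}$. Let $1\le y,D,Y\le x$. Let $\mathcal D$ be a set of integers $d\le D$ that are coprime to $q_\pi$ and have squarefull part at most $Y$. If $n=3$, suppose also that each $d\in\mathcal D$ is a product of two integers not exceeding $D^{1/2}$. Then
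\[
\sum_{d\in\mathcal D}\max_{(b,d)=1}\Big|\sum_{m\equiv b\md d}\lambda_\pi(m)w_1\Big(\frac my\Big)\Big|\ll x^{o(1)}Y^3\cdot\begin{cases}D^{3/2}&\text{if }n\le2,\\ D^{7/4}+x^{1/2}D^{7/8}&\text{if }n=3.\end{cases}
\]
\end{proposition}

\begin{proof}
Fix a class $b$ for each $d$, and detect the congruence with characters modulo $d$. Each is induced by a primitive character $\chi_0\chi$ of conductor $f_0f$. Here $f_0\le Y$ is squarefull, $f$ is squarefree, and $(f_0,f)=1$. Write $d=gf_0f$. Removing the Euler factors at $p\mid g$ gives
\[
\sum_{(m,d)=1}\lambda_\pi(m)\chi_0\chi(m)w_1\Big(\frac my\Big)=\sum_{k\mid g^n}\mu_\pi(k)\chi_0\chi(k)\sum_m\lambda_\pi(m)\chi_0\chi(m)w_1\Big(\frac{km}y\Big).
\]
By \eqref{local}, $|\mu_\pi(k)|/\varphi(d)\ll x^{o(1)}g^{-3/5}/\varphi(f)$. Fix $g$, $k$, the parity of $\chi$, and one of the $O(Y^{3/2})$ characters $\chi_0$. Only those $f$ coprime to $k$ contribute.

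Apply Mellin inversion and \eqref{FE}, and then sum over $\chi$ with the weight $1/\varphi(f)$. We detect the parity by $(1\pm\chi(-1))/2$ and use $\fg(\chi_0\chi)=\chi_0(f)\chi(f_0)\fg(\chi_0)\fg(\chi)$. We are left with $O(1)$ sums of the form
\[
\mathcal T=\sum_f f^{-1/2}\Big|\int_{(-1/\cL)}\widetilde w_1(s)\Big(\frac yk\Big)^s(f_0f)^{n(1/2-s)}G_\pm(s)\sum_l\frac{\overline{\lambda_\pi(l)\chi_0(l)}}{l^{1-s}}K_f(c_fl)\,ds\Big|,
\]
where $(c_f,f)=1$ and $gf_0f\in\mathcal D$. The Mellin transform satisfies $\widetilde w_1(s)\ll_j x^{o(1)}(1+|s|)^{-j}$ in vertical strips. If $n\le2$, the first part of Lemma \ref{Kf} gives $\mathcal T\ll x^{o(1)}Y(D/g)^{3/2}$, and the result follows on summing over $g$, $k$ and $\chi_0$.

Let $n=3$. Choose for each $f$ one factorization $f=f_1f_2$ with $f_1,f_2\le D^{1/2}$, and restrict to $f_i\sim F_i$. Put $F=F_1F_2$, so that $F\le D/g$. We claim that if $|a_l|\le|\lambda_\pi(l)|$, then for all $T\ge1/2$,
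\begin{equation}\label{keyI}
\sum_f\Big|\sum_{l\sim T}a_lK_f(c_fl)\Big|\ll x^{o(1)}\big(F_1F_2^{1/2}T+F_1^{5/4}F_2^{3/2}T^{1/2}\big).
\end{equation}
To see this, replace the absolute values by unimodular coefficients and apply the Cauchy--Schwarz inequality in $f_1$ and $l$. By \eqref{l2} and Lemma \ref{Kf}, the square of the left side is
\[
\ll x^{o(1)}F_1T\cdot F_1\big(F_2T+F_2^2(F_1F_2^2)^{1/2}\big),
\]
which proves the claim.

Split the series in $\mathcal T$ at $l=F^3/x$, move the finite part to $\re s=1/2$, and decompose dyadically. The blocks with $T\gg F^3/x$ contribute \eqref{keyI} times $x^{o(1)}Y^{3/2}FT^{-1-1/\cL}$. The blocks with $T\ll F^3/x$ contribute \eqref{keyI} times $x^{1/2+o(1)}(FT)^{-1/2}$. Therefore
\[
\mathcal T\ll x^{o(1)}Y^{3/2}\big(F_1^2F_2^{3/2}+x^{1/2}F_1^{3/4}F_2\big)\ll x^{o(1)}Y^{3/2}g^{-3/4}\big(D^{7/4}+x^{1/2}D^{7/8}\big).
\]
Since $\sum_g g^{-3/5-3/4}$ converges, the proposition follows.
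\end{proof}

\section{A bilinear form: Proof of Theorem \ref{thm3}}

By \eqref{sizes}, we always have $N\le x^{1/2}$, $L\le x^{5\eta}N$ and $MN\ge x^{1-6\eta}$. Put $R_0=x^{-\eta/2}N$. We first write
\[
\xi_d=\sum_{qr=d}c(q,r),\qquad |c(q,r)|\le\tau(q),
\]
with $c$ supported on $r\le R_0$, $qr\le x^{3/5}$ and $(qr,P)=1$.

In case (W2), let $r$ be the largest divisor of $d$ not exceeding $R_0$, and put $c(d/r,r)=\xi_d$. In case (W1), put $U_0=(x^{-\eta}M/N)^{1/2}$ if $N=L$, and $U_0=1$ otherwise. Put $V_0=x^{3/5-\eps}/(R_0U_0)$. Then $U_0,V_0\ge1$, and
\begin{equation}\label{UV}
NU_0^2\le x^{-\eta}M,\qquad LU_0\le x^{1/2+2\eta},\qquad V_0\le x^{1/10-\eps+4\eta}.
\end{equation}
Write $\xi=\xi'*\xi''*\xi'''$, with the factors supported on integers coprime to $P$ and at most $R_0$, $U_0$ and $V_0$ respectively. Put $c(q,r)=\xi'_r(\xi''*\xi''')_q$.

\subsection{Dispersion}
We may restrict to $r\sim R$, where $1/2\le R\le R_0$. Fix a smooth $\psi\ge0$ that is supported on $[1/2,3]$ and equals $1$ on $[1,2]$. By the Cauchy--Schwarz inequality, the square of the sum in the theorem is $\ll\|\alpha\|^2R\cS$, where
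\[
\cS=\sum_{r\sim R}\sum_m\psi\Big(\frac mM\Big)\Big|\sum_qc(q,r)\sum_{\substack{l\\ ml\equiv a\md{qr}}}\beta_l\Big|^2.
\]
It suffices to prove that
\begin{equation}\label{goalS}
R\cS\ll\cL^{9}M\big(Z\Delta^2+Z^{-1}N\|\beta\|^2\big).
\end{equation}

Expand the square, and write the two values of $q$ as $gq_1$ and $gq_2$ with $(q_1,q_2)=1$. The congruences $ml_i\equiv a\md{rgq_i}$ have a common solution exactly when
\begin{equation}\label{solv}
(l_1,rgq_1)=(l_2,rgq_2)=1,\qquad l_1\equiv l_2\md{rg}.
\end{equation}
They then define one class $m_0$ modulo $W=rgq_1q_2$. Write
\[
\sum_{m\equiv m_0\md W}\psi\Big(\frac mM\Big)=\widehat\psi(0)\frac MW+E,
\]
and correspondingly $\cS=\cS_0+\cS_1$.

\subsection{The zero frequency}
Detect the last condition in \eqref{solv} with characters. Since $\sum\tau(gq_1)\tau(gq_2)/(gq_1q_2)\ll\cL^8$, we obtain
\[
R\cS_0\ll\cL^8M\max_{g,q\le x}\ \sum_{\substack{r\sim R\\(rg,P)=1}}\frac1{\varphi(rg)}\sum_{\chi\md{rg}}\Big|\sum_{(l,q)=1}\beta_l\chi(l)\Big|^2.
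\]
If $g>x^\delta$, orthogonality bounds the sum over $r$ by $O((N/g+R)\|\beta\|^2)=O(x^{-\delta}N\|\beta\|^2)$.

If $g\le x^\delta$, then $rg\le x^{-\delta}N$. Write $rg=fk$, where $f$ is the conductor of $\chi$, and use $\varphi(rg)\ge\varphi(f)\varphi(k)$. For fixed $k$, the conductors $f\le Z$ contribute at most $Z\Delta^2/\varphi(k)$. By the large sieve \cite[Theorem 7.13]{IK}, applied to dyadic ranges of $f$, the others contribute $\ll(N/Z+x^{-\delta}N)\|\beta\|^2/\varphi(k)$. Summing over $k$ shows that $\cS_0$ satisfies \eqref{goalS}.

\subsection{Degenerate terms}
Let $\kappa$ be the largest divisor of $l_1$ composed of primes dividing $l_2$. We bound trivially the terms of $\cS_1$ with $l_1=l_2$, or $g>x^\delta$, or $\kappa>x^\delta$. That is, we bound $|E|$ by the sum over $m$ plus $O(M/W)$, and use that $gq_i$ divides $ml_i-a\ne0$.

If $l_1=l_2$, each pair $(r,l_1)$ contributes $\ll x^{o(1)}|\beta_{l_1}|^2M/r$. So these terms contribute $\ll x^{o(1)}RM\|\beta\|^2$ to $R\cS_1$.

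If $l_1\ne l_2$, there are $x^{o(1)}$ pairs $(r,g)$ with $rg\mid l_1-l_2$. Each has $rg\le N\le M$, so it contributes $\ll x^{o(1)}|\beta_{l_1}\beta_{l_2}|M/g$ to $R\cS_1$. Thus the terms with $g>x^\delta$ contribute $\ll x^{-\delta+o(1)}MN\|\beta\|^2$. Next, the radical $\rad(\kappa)$ divides $l_1-l_2$, and $\sum_\kappa\kappa^{-\sigma}/\rad(\kappa)$ converges for every $\sigma>0$. So the number of pairs $l_1\ne l_2$ in $I$ with $\kappa>x^\delta$ is
\[
\ll\sum_{x^\delta<\kappa\le2L}\Big(\frac N\kappa+1\Big)\frac N{\rad(\kappa)}\ll x^{-\delta/2}N^2.
\]
By the Cauchy--Schwarz inequality, these pairs contribute $\ll x^{-\delta/4+o(1)}MN\|\beta\|^2$. All three bounds are acceptable in \eqref{goalS}.

\subsection{Reduction to exponential sums}
Fix $g,\kappa\le x^\delta$. We split $q\mapsto c(gq,r)$ into $x^{o(1)}$ pieces $c_i(q,r)$, each supported on a range $q\asymp Q_i$. In case (W2) we use a dyadic partition. In case (W1) we use
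\[
(\xi''*\xi''')_{gq}=\sum_{g=g'g''}\ \sum_{\substack{uv=q\\ (u,g'')=1}}\xi''_{g'u}\xi'''_{g''v},
\]
fix $g'$, and restrict to $u\sim U_i\le U_0$ and $v\sim V_i\le V_0$. In that case $Q_i=U_iV_i$.

Fix one piece for $q_1$ and one for $q_2$, and put
\[
H=x^{2\delta}RQ_1Q_2/M.
\]
Poisson summation gives
\[
E=\frac MW\sum_{0<|h|\le H}\widehat\psi\Big(\frac{hM}W\Big)e\Big(\frac{hm_0}W\Big)+O(x^{-10}),
\]
so we may assume that $H\ge1$. Separate the variables by Mellin inversion of $\widehat\psi(\pm\,\cdot\,)$ on the line $\re s=1/\cL$. The resulting powers of $q_i$ are completely multiplicative, and after normalization we absorb them into $c_i$. The contribution to $R\cS_1$ is then $\ll x^{o(1)}M\cR/(Q_1Q_2)$, where
\[
\cR=\sum_{r,l_1,l_2}|\beta_{l_1}\beta_{l_2}|\,\Big|\sum_{\substack{q_1,q_2\\(q_1,q_2)=(l_1,q_1)=(l_2,q_2)=1}}c_1(q_1,r)\overline{c_2(q_2,r)}\sum_{0<|h|\le H}z_h\,e\Big(\frac{hm_0}W\Big)\Big|
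\]
for some $|z_h|\le1$. The outer sum is over $r\sim R$ and $l_1,l_2\in I$ with $(l_1l_2,rg)=1$, with the given value of $\kappa$, and with
\[
l_1-l_2=kgr,\qquad 0<|k|\le K:=N/R.
\]
It has $O(N^2)$ terms, and the sum of $|\beta_{l_1}\beta_{l_2}|^2$ over them is $\ll x^{o(1)}\|\beta\|^4$. As $\delta$ is small in terms of $\eta$, the theorem will follow from
\begin{equation}\label{goalR}
\cR^2\ll x^{-\eta+O(\delta)}\cR_0^2,\qquad \cR_0:=Q_1Q_2N\|\beta\|^2.
\end{equation}

We need a reciprocity formula for $m_0/W$. Write $l_1=\kappa l$. Then $(\kappa l_2q_1,lq_2)=1$. Define integers $t,t'$ by $m_0l_1=a+rgq_1t$ and $m_0l_2=a+rgq_2t'$. Eliminating $m_0$ gives $l_2q_1t-l_1q_2t'=ak$. Hence $t\equiv ak\,\overline{l_2q_1}\md{lq_2}$, while $t\equiv-a\,\overline{rgq_1}\md\kappa$ by definition. Since $m_0/W=t/(\kappa lq_2)+a/(l_1W)$, we find that
\begin{equation}\label{recip}
\frac{m_0}W\equiv\frac{ak\,\overline{\kappa l_2q_1}}{lq_2}-\frac{a\,\overline{lW}}{\kappa}+\frac a{l_1W}\md1.
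\end{equation}
Dropping the last term changes $\cR$ by $\ll x^{O(\delta)}\cR_0H/(LM)$. This is negligible, because $H\le x^{3/4}$.

\subsection{Triply well-factorable weights}
Here $q_i=u_iv_i$. Put $U=U_1U_2$ and $V=V_1V_2$, so that $UV=Q_1Q_2$. By \eqref{UV},
\begin{equation}\label{KH}
H\le KH=x^{2\delta}NUV/M\le V.
\end{equation}
Move $u_1$ and $u_2$ outside the absolute value, and fix $h,v_1,v_2$ modulo $\kappa$. The middle term of \eqref{recip} then contributes a constant phase to the inner sum. Put $y_1=l_2u_1$ and $y_2=lu_2$. Up to a factor $x^{O(\delta)}$, it remains to bound
\[
\sum_{0<|k|\le K}\sum_{y_1,y_2}\nu(k,y_1,y_2)|F_k(y_1,y_2)|,
\]
where
\[
F_k(y_1,y_2)=\sum_{\substack{h,v_1,v_2\\(\kappa y_1v_1,y_2v_2)=1}}\theta(h,v_1,v_2)\,e\Big(\frac{ahk\,\overline{\kappa y_1v_1}}{y_2v_2}\Big).
\]
Here $\theta$ is bounded, and $\nu$ is the sum of $|\beta_{l_1}\beta_{l_2}|$ over the $x^{o(1)}$ tuples $(r,l_1,l_2,u_1,u_2)$ that give $(k,y_1,y_2)$. Thus $\sum\nu^2\ll x^{o(1)}U\|\beta\|^4$.

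We may assume that every $v_1$ in the support of $\theta$ is coprime to every $v_2$ in that support, at the cost of allowing $|\theta|\le x^{o(1)}$. This is a version of a device of Fouvry. Colour each prime red or blue, independently and with equal probability. For coprime $v_1$ and $v_2$, the probability that all primes of $v_1$ are red and all primes of $v_2$ are blue is $2^{-\omega(v_1v_2)}\ge x^{-o(1)}$, where $\omega$ counts distinct prime factors. So $\theta$ is an average of coefficients of the required kind.

Choose a smooth $G\ge0$ with $G(y_1,y_2)\ge1$ on the support of $\nu$ and with $\sum G(y_1,y_2)\ll N^2U$. If $N=L$, a standard cutoff to $y_1\asymp LU_1$ and $y_2\asymp LU_2/\kappa$ will do. If $N<L$, then $u_1=u_2=1$, and we smooth the conditions $y_1\in I$ and $\kappa y_2\in I$ at scale $N$. As $L\le x^{5\eta}N$, in both cases $G$ satisfies the hypothesis of Lemma \ref{DI} with $\eta_0=O(\eta)$. By the Cauchy--Schwarz inequality,
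\begin{equation}\label{CS1}
\cR^2\ll x^{O(\delta)}U\|\beta\|^4\,K\max_k\sum_{y_1,y_2}G(y_1,y_2)|F_k(y_1,y_2)|^2.
\end{equation}

Open the square, with second variables $h',v_1',v_2'$. Put $v=v_1v_2$, $v'=v_1'v_2'$, and
\[
j=ak(hv'-h'v),\qquad s_1=\kappa v_1v_1',\qquad s_2=v_2v_2'.
\]
The coprimality conditions become $(s_1y_1,s_2y_2)=1$, and the phase becomes $j\,\overline{s_1y_1}/(s_2y_2)$. There are $\ll x^{o(1)}HV$ tuples with $j=0$, and they contribute $\ll x^{o(1)}HVN^2U$.

For $j\ne0$, collect the coefficients into $b(j,s_1,s_2)$. Each pair $(s_1,s_2)$ arises from $x^{o(1)}$ choices of the $v_i$ and $v_i'$. So $\|b\|^2$ is at most $x^{o(1)}$ times the number of solutions of $(h-\tilde h)v'=(h'-\tilde h')v$. By \eqref{KH}, this gives
\[
\|b\|^2\ll x^{o(1)}H^2(V^2+HV)\ll x^{o(1)}H^2V^2.
\]
Also $|j|\ll KHV\le V_0^4$. We apply Lemma \ref{DI} with $Y=LU_0$ and $S\asymp x^\delta V_0^2$. By \eqref{UV}, the terms with $j\neq0$ contribute
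\[
\ll x^{O(\eta)}HV\big(xV_0^8+x^{3/2}V_0^5\big)^{1/2}\ll x^{1-2\eps}HV.
\]
Inserting both bounds into \eqref{CS1} and using \eqref{KH}, we get
\[
\cR^2\ll x^{O(\delta)}\cR_0^2\Big(\frac{NU}M+\frac{x^{1-2\eps}}{MN}\Big).
\]
Since $NU\le x^{-\eta}M$ and $MN\ge x^{1-6\eta}$, this proves \eqref{goalR} in case (W1).

\subsection{Smooth moduli: long factors}\label{sec:long}
Assume (W2), and put $\varpi=1/180-\eps$. Now $W$ is squarefree and $x^\eta$-smooth. If $r\le x^{-\eta}R_0$, then $c(q,r)=0$ unless $q=1$. Since $H\ge1$, we therefore have $R\gg x^{-3\eta/2}N$. Hence
\begin{equation}\label{H}
RQ_i\ll x^{1/2+\varpi},\qquad K\ll x^{O(\eta)},\qquad H\ll x^{2\varpi+O(\eta)}.
\end{equation}

Suppose first that $N\ge x^{13/45}$. Let $u$ be the largest divisor of $q_1q_2$ not exceeding $x^{-\eta}M/R$, and let $v=q_1q_2/u$. Put $u_i=(u,q_i)$ and $v_i=(v,q_i)$. Restrict to $u\sim U$, and put $V=Q_1Q_2/U$, so that $v\asymp V$. Either $v=1$ or $u>x^{-2\eta}M/R$. Therefore
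\begin{equation}\label{HV}
H/V\le x^{2\delta-\eta},\qquad V\ll x^{2\eta}H.
\end{equation}

Apply the Cauchy--Schwarz inequality in $r,l_1,l_2,u_1,u_2$, keeping $h,v_1,v_2$ inside. Then drop the condition on $\kappa$, and write $l_1=t$ and $l_2=t-kgr$ with $t\in I$. There are $\ll x^{o(1)}NU$ tuples $(r,k,u_1,u_2)$. Opening the square gives
\begin{equation}\label{CS2}
\cR^2\ll x^{o(1)}U\|\beta\|^4\cdot NU\big(NHV+H^2V^2\Sigma\big)=x^{o(1)}\cR_0^2\Big(\frac HV+\frac{H^2\Sigma}N\Big).
\end{equation}
Here $\Sigma$ is the maximum, over the tuples with $hv'\ne h'v$, of
\[
\Big|\sum_{t\in I}e\Big(\frac{hm_0}{rguv}-\frac{h'm_0'}{rguv'}\Big)\Big|,
\]
in which $t$ is subject to the coprimality conditions of \eqref{solv}.

By the Chinese remainder theorem, the summand is a product of functions of $t$ modulo $p$, each bounded by $1$, over the primes $p\mid\rho:=rgu[v,v']$. For $p\mid ru_i$ the factor is
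\[
e\big(a(hv'-h'v)\,\overline{(rguvv'/p)\,l_i}\,/p\big).
\]
It has the form required in Lemma \ref{vdC} unless $p\mid hv'-h'v$. The product $\rho_0$ of the remaining primes of $\rho$ is at most $gvv'|hv'-h'v|\ll x^{O(\eta)}H^4$, so $\rho_0\le x^{1/20}$. Moreover, $\rho$ is $x^\eta$-smooth, and
\[
x^{1/4}\le\rho\ll MHV\ll x^{1+4\varpi+O(\eta)}/N.
\]
So we can choose $\rho_1$ with $\rho_0\mid\rho_1\mid\rho$ and $x^{-\eta}\rho^{1/3}<\rho_1\le\rho^{1/3}$. Lemma \ref{vdC} gives $\Sigma\ll x^{O(\eta)}(N^{1/2}\rho^{1/6}+N\rho^{-1/6})$. Since $\frac16+\frac{14}{3\cdot180}=\frac23\cdot\frac{13}{45}$, it follows that
\[
\frac{H^2\Sigma}N\ll x^{O(\eta)}\big(x^{1/6+14\varpi/3}N^{-2/3}+x^{4\varpi-1/24}\big)\ll x^{-\eps}.
\]
With \eqref{HV} and \eqref{CS2}, this proves \eqref{goalR}.

\subsection{Smooth moduli: short factors}
It remains to treat $N=L<x^{13/45}$. Now let $u$ be the largest divisor of $q_2$ not exceeding $x^{-\eta}M/(RQ_1)$. This quantity exceeds $1$ by \eqref{H}. Put $v=q_2/u$, restrict to $u\sim U$, and put $V=Q_2/U$. Then \eqref{HV} holds again.

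Use \eqref{recip}, move $u$ and $t=q_1$ outside the absolute value, and fix $h$ and $v$ modulo $\kappa$. The Cauchy--Schwarz inequality gives
\[
\cR^2\ll x^{O(\delta)}Q_1U\|\beta\|^4\sum_{r,l_1,l_2,u}\ \sum_{t\asymp Q_1}\Big|\sum_{\substack{h,v\\(t,luv)=1}}\theta\,e\Big(\frac{ahk\,\overline{\kappa l_2t}}{luv}\Big)\Big|^2.
\]
The coefficient $\theta$ is bounded and independent of $t$. It vanishes unless $uv$ is squarefree, $x^\eta$-smooth and coprime to $l_2$. Open the square, and put $j=ak(hv'-h'v)$ and $\rho=luvv'$. The sum over $t$ becomes
\[
\Sigma'=\sum_{\substack{t\asymp Q_1\\(t,\rho)=1}}e\Big(\frac{j\,\overline{\kappa l_2t}}\rho\Big).
\]
The terms with $j=0$ contribute $\ll x^{O(\delta)}\cR_0^2H/V$ to $\cR^2$.

Let $s$ be the squarefull part of $lu$. There are $\ll x^{-1/40+o(1)}NU$ pairs $(l,u)$ with $s>x^{1/20}$, and each occurs with $O(N)$ pairs $(r,l_2)$. By the trivial bound for $\Sigma'$, they contribute $\ll x^{O(\delta)}\cR_0^2H^2x^{-1/40}$.

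Suppose that $j\ne0$ and $s\le x^{1/20}$. Let $\rho_0$ be the largest divisor of $\rho$ composed of primes dividing $jsvv'$. Then $\rho/\rho_0$ is squarefree and coprime to $j\rho_0$. We have
\[
\rho_0\le s|j|(vv')^2\ll x^{1/20+O(\eta)}H^6,
\]
so $\rho_0\le x^{1/8}$. The inequality $H\ge1$ implies that $Q_2\ge x^{-2\delta}M/(RQ_1)$. Together with \eqref{H} and \eqref{HV}, this gives
\[
x^{0.49}\le\rho\ll x^{1/2+3\varpi+O(\eta)}.
\]
Multiply $\rho_0$ by the remaining primes of $u$, one at a time, for as long as the product stays at most $x^{1/6+\varpi}$. Call the result $\rho_1$, and put $\rho_2=\rho/\rho_1$. Since $\rho_2>x^{3/10}>l$, the primes of $u$ have not been exhausted. Hence $\rho_1>x^{1/6+\varpi-\eta}$ and $\rho_2\ll x^{1/3+2\varpi+O(\eta)}$. Lemma \ref{vdC} now gives
\[
\Sigma'\ll Q_1^{1/2}x^{1/12+\varpi/2+O(\eta)}+Q_1x^{-1/40}.
\]
By \eqref{H}, $H^2Q_1^{-1/2}=H^{3/2}(x^{2\delta}RQ_2/M)^{1/2}\ll x^{-1/4+7\varpi/2+O(\eta)}N^{1/2}$. Collecting the three contributions, we obtain
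\[
\cR^2\ll x^{O(\delta)}\cR_0^2\Big(\frac HV+x^{-1/6+4\varpi+O(\eta)}N^{1/2}+x^{4\varpi-1/40+O(\eta)}\Big).
\]
The last two terms are $O(x^{-\eps})$, because $\frac16-\frac4{180}=\frac12\cdot\frac{13}{45}$ and $\frac4{180}<\frac1{40}$. This proves \eqref{goalR} in the last case, and with it Theorem \ref{thm3}.\qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We keep the notation of Section \ref{sec:red} and show that $S_i\ll x\cL^{-A}$ for $i=1,2,3$.

\subsection{The sums $S_1$ and $S_2$}
These are linear combinations of the sums
\begin{equation}\label{TI}
\sum_d\xi_d\sum_{km\equiv a\md d}\lambda_\pi(m)w_1(km/x),\qquad k\le X^2,
\end{equation}
where $w_1(t)$ is $w(t)$ or $w(t)\log(xt/k)$. By \eqref{l2}, the absolute values of the coefficients have sum at most $x^{3\eta}$.

Let $Y=x^{20\eta}$. There are $\ll x\cL Y^{-1/2}$ integers $m'\le x$ for which $m'-a$ has a divisor $d\le x^{3/5}$ with squarefull part above $Y$. By \eqref{l2} and the Cauchy--Schwarz inequality, such $d$ contribute $\ll x^{1-5\eta+o(1)}$ to \eqref{TI}.

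For the other $d$ we use Proposition \ref{typeI} with $y=x/k$ and $D=x^{\vartheta_n-\eps}$. Only $d$ coprime to $k$ contribute, and then $m\equiv a\overline k\md d$. When $n=3$, each $d$ is a product of two integers at most $D^{1/2}$. In Theorem \ref{thm1} this holds by the factorability of $\xi$, and in Theorem \ref{thm2} it holds because $d$ is smooth. So these moduli contribute $\ll x^{1-7\eps/8+O(\eta)}$. We conclude that $S_1,S_2\ll x^{1-\eta}$.

\subsection{The sum $S_3$}
Restrict the arguments of $b_\pi$ and $\Lambda_\pi^>$ to dyadic intervals $(L_1,2L_1]$ and $(L_2,2L_2]$. We may assume that $L_1,L_2\ge X$ and $x\cL^{-B}/4\le L_1L_2\le x$. Separate the variables by
\[
w(z)=\frac1{2\pi}\int_{-\infty}^\infty\widetilde w(it)z^{-it}\,dt,\qquad\text{where}\quad\int_{-\infty}^\infty|\widetilde w(it)|(1+|t|)\,dt\ll\cL^{3B+1}.
\]
This twists both sequences by $m^{-it}$. We apply Theorem \ref{thm3} with $Z$ a large power of $\cL$.

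Suppose first that $\min\{L_1,L_2\}\le x^{1/2-\eta}$. Let $\beta$ be the shorter sequence, and take $N=L=\min\{L_1,L_2\}$. Then \eqref{sizes} holds. Lemma \ref{SW} and partial summation give $\Delta\ll(1+|t|)N/Z$.

Otherwise, both $L_1$ and $L_2$ lie in $[x^{1/2-\eta},x^{1/2+\eta}]$. Take $L=L_1$ and $M=L_2$. Cut $(L,2L]$ into intervals of a common length $N\in[x^{1/2-3\eta},2x^{1/2-3\eta}]$, and let $\beta$ be the restriction of $b_\pi(l)l^{-it}$ to one of them. Again \eqref{sizes} holds. The power saving in Lemma \ref{SW} gives
\[
\Delta\ll(1+|t|)XL^{4/5}\ll(1+|t|)N/Z.
\]
We sum over the $L/N$ intervals by the Cauchy--Schwarz inequality.

In both cases, Theorem \ref{thm3} and \eqref{l2} bound the dyadic block by $\ll(1+|t|)x\cL^{C+15}Z^{-1/2}$. Hence $S_3\ll x\cL^{3B+C+18}Z^{-1/2}$. Taking $Z$ large enough completes the proof.\qed

\section{Arithmetic applications: Proofs of Corollaries \ref{cor1} and \ref{cor2}}

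Let $E_0(x;d)=\#\{p\le x:p\equiv a\md d\}-\li(x)/\varphi(d)$ for $(d,a)=1$. By Maynard \cite[Theorem 1.1]{May}, the sum of $\xi_dE_0(x;d)$ is $\ll x\cL^{-A}$ under (W1). By Polymath \cite[Theorem 1.1]{Pol}, the same holds under (W2) when $\eta$ is small, since $1/180<7/300$.

\begin{proof}[Proof of Corollary \ref{cor1}]
Every irreducible representation $\varrho$ of $G$ is induced from a one-dimensional character of a subgroup of index $n\le3$, and $n\le2$ if $G$ is dihedral. By class field theory and automorphic induction from quadratic and cubic fields \cite{JL,JPSS}, each nontrivial $\varrho$ corresponds to some $\pi_\varrho\in\mathfrak F_n$. This representation is unramified outside $D_K$, and $\lambda_{\pi_\varrho}(p)=\operatorname{tr}\varrho(\mathrm{Frob}_p)$ for $p\nmid D_K$. Orthogonality of characters gives
\[
E(x;d)=\frac{|\mathcal C|}{|G|}\Big(E_0(x;d)+\sum_{\varrho\ne1}\overline{\operatorname{tr}\varrho(\mathcal C)}\sum_{\substack{p\le x\\p\equiv a\md d}}\lambda_{\pi_\varrho}(p)\Big)+O(1).
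\]
The corollary follows from Theorems \ref{thm1} and \ref{thm2} and the bounds for $E_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Gelbart and Jacquet \cite{GJ}, $\Pi=\operatorname{Sym}^2\pi$ lies in $\mathfrak F_3$. For $p\nmid q_\pi$ we have $\lambda_\pi(p)^2=1+\lambda_\Pi(p)$, and $\lambda_\pi(p)\in[-2,2]$ by Deligne's bound. Therefore
\[
8\cdot\mathbf 1_{\pm\lambda_\pi(p)>0}\ge\lambda_\pi(p)^2\pm2\lambda_\pi(p)=1+\lambda_\Pi(p)\pm2\lambda_\pi(p).
\]
For large $D$ we have $2D\le x^{1/2+1/180-10^{-4}}$. Apply Theorem \ref{thm2} to $\pi$ and to $\Pi$, together with the bound for $E_0$. For all but $O(D(\log D)^{-A})$ of the moduli in question, the right side has sum $(1+o(1))\li(x)/\varphi(d)$ over the primes $p\le x$ with $p\equiv a\md d$. The corollary follows.
\end{proof}

\end{document}
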